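\documentclass[11pt,reqno,oneside]{amsart}
\usepackage{amssymb}
\usepackage{amsfonts}
\title[Equivariant quantizations and Duflo's conjecture]{Equivariant Quantizations and Duflo's Conjecture on the Centre of the Algebra of Invariant Differential Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{lem}{Lemma}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
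\newcommand{\fv}{\mathfrak{v}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}
\begin{abstract}
M. Duflo conjectured in 1986 that the centre of the algebra of invariant differential operators on a homogeneous space is isomorphic to the Poisson centre of the algebra of invariant symbols. We prove this for every action of a linear algebraic group that admits an equivariant quantization and whose invariant symbols separate the generic orbits. The group need not be reductive and the invariant operators need not commute. Without the separation hypothesis, we quantize multiplicatively all the invariant symbols that are algebraic over the moment map, as F. Knop did for reductive groups. We deduce the conjecture for all Riemannian homogeneous spaces of connected linear Lie groups. The main step is a reduction to positive characteristic.
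\end{abstract}
\maketitle

\section{Introduction}
A group $G$ that acts on a manifold $M$ also acts on the algebra $\cD_\lambda(M)$ of differential operators on $\lambda$-densities and on the Poisson algebra $\cS(M)$ of \emph{symbols}, the fibrewise polynomial functions on $T^*M$. An \emph{equivariant quantization}, in the terminology of P. Lecomte and V. Ovsienko \cite{LO}, identifies these two representations and respects principal symbols. One exists when $G$ preserves a linear connection. By the theorem of M. Bordemann \cite{Bor}, for which P. Mathonet and F. Radoux \cite{MR} gave a proof and an explicit formula based on Cartan connections, it is enough that $G$ preserve a projective class of connections.

Such a map identifies the invariant symbols with the invariant operators, but only as vector spaces. As pointed out in \cite{LO,MR}, a quantization deforms the product of symbols. The deformed product is in general not commutative, even on the invariants. The natural question is then whether the \emph{centre} survives the deformation unchanged.

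This is a conjecture of M. Duflo \cite{Du86}: on a homogeneous space $G/H$, the centre of $\cD_{1/2}(G/H)^G$ should be isomorphic to the Poisson centre of $\cS(G/H)^G$. (He also allows a twist by a character of $H$, which we do not consider.) For $H=\{1\}$, it is Duflo's theorem \cite{Du77} on the centre of an enveloping algebra.

For reductive groups, the question was answered by F. Knop \cite{Knop}. Nilpotent groups are studied in \cite{CG,BF}. C. Torossian \cite{To93}, and then A. Cattaneo and C. Torossian \cite{CT}, studied symmetric spaces and attached characters of the algebra of invariant operators to polarizations. The Riemannian case, where $H$ is compact, was taken up by L. Rybnikov \cite{Ryb}. He proved the conjecture when $G$ is the semi-direct product of $H$ and a Heisenberg group, and he obtained an isomorphism after localization for a wider class of spaces. We refer to \cite{To07} for a survey, and to \cite{Gri}, where the conjecture is described as largely open for the spaces whose isotropy algebra has an invariant complement.

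In this paper, we consider an arbitrary linear algebraic group acting on a smooth variety $X$. We assume that every invariant symbol can be quantized by an invariant operator, as happens when an equivariant quantization exists. We show that the invariant symbols that are algebraic over the moment map can then be quantized by an \emph{algebra homomorphism} into the centre of $\cD_\lambda(X)^G$, for every $\lambda$. If the invariant symbols separate the generic orbits, this is an isomorphism between the two centres (theorem \ref{main}). In particular, Duflo's conjecture holds for $G/H$ whenever $G$ is a connected linear Lie group, algebraic or not, and $H$ is compact (theorem \ref{riem}).

The difficulty is to produce central operators, since a quantization of a Poisson central symbol has no reason to be central. We first construct the operator as a formal series at the generic point of $T^*X$, in the spirit of the orbit method \cite{Du82,To93}. We then prove that its successive terms have no poles. For this we reduce modulo a large prime $p$, where every differential operator is integral over the ring of $p$-th powers of symbols. Comparing operators and symbols in this way is an idea of Y. Tsuchimoto \cite{Tsu} and of A. Belov-Kanel and M. Kontsevich \cite{BK,Kon}.

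\section{Problem setting}
Throughout, $X$ is a smooth irreducible complex algebraic variety of dimension $m\geq1$, $G$ is a linear algebraic group acting on $X$, and $\lambda\in\C$. We fix a faithful representation of $G$. Standard facts on algebraic groups may be found in \cite{Borel}.

\subsection{Differential operators and symbols}
We write $\cD_\lambda(X)$ for the algebra of algebraic differential operators on the $\lambda$-th power of the canonical bundle, $\cS(X)=\bigoplus_k\cS^k(X)$ for the algebra of regular functions on $T^*X$, and $\sigma:\cD^k_\lambda(X)\to\cS^k(X)$ for the principal symbol. A \emph{chart} is an affine open set $X^\circ$ with \'etale coordinates $x^1,\dots,x^m$. The volume form $dx$ identifies $\cD_\lambda(X^\circ)$ with the operators on functions, and the Lie derivative along a vector field $v$ becomes $v+\lambda\operatorname{div}v$.

We shall use the graded algebra
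\[\cD_\hbar(X)=\bigoplus_{k\geq0}\hbar^k\cD^k_\lambda(X).\]
On a chart, it is generated by the functions, $\hbar$ and the $\hbar\partial_i$, and its quotient by $\hbar$ is $\cS(X^\circ)$.

For $X=G/H$, one has
\begin{equation}\label{hom}
\cS(X)^G=S(\g/\h)^H,\qquad \cD_\lambda(X)^G=\big(U(\g)/U(\g)\h_\lambda\big)^H,
\end{equation}
where $\h_\lambda$ is $\h$ shifted by its character on $\lambda$-densities \cite{Koo}. The same formulas, with complexified Lie algebras, describe the complex-valued invariants of a real homogeneous space.

\subsection{Collective symbols}
The action defines a homomorphism $Y\mapsto Y_X$ from $\g$ to vector fields, and a moment map $\mu:T^*X\to\g^*$, $\mu(\zeta)(Y)=\langle\zeta,Y_X\rangle$. Let $U_\hbar(\g)$ be the algebra with relations $YY'-Y'Y=\hbar[Y,Y']$. We map it to $\cD_\hbar(X)$ by sending $Y$ to $\hbar$ times the Lie derivative along $Y_X$, and we omit this map from the notation. Its image commutes with $\cD_\hbar(X)^G$.

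\begin{defi}
An invariant symbol $f$ is \emph{collective} if it is algebraic over the field generated by the components of $\mu$, or equivalently if $df$ vanishes on $\ker d\mu$ at generic points. These symbols form a graded algebra $\cZ(X)$.
\end{defi}

For reductive groups, this algebra is the one considered in \cite{Knop}. It lies in the Poisson centre of $\cS(X)^G$, because the Hamiltonian fields of invariant functions lie in $\ker d\mu$. We say that the invariant symbols \emph{separate the generic orbits} if every invariant rational function on $T^*X$ is algebraic over the field they generate.

\begin{prop}\label{sep}
The algebra $\cZ(X)$ is the whole Poisson centre of $\cS(X)^G$ if the invariant symbols separate the generic orbits, or if the generic orbits in $T^*X$ are coisotropic. The first condition holds for $X=G/H$ when the identity component $H^\circ$ has no nontrivial character, and when $H$ is reductive and preserves a nondegenerate quadratic form on $\g/\h$.
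\end{prop}
\begin{proof}
The space $\ker d\mu$ is the symplectic orthogonal of the tangent space to the orbit. Under the first condition, by Rosenlicht's theorem, it is generically spanned by the Hamiltonian fields of invariant symbols. Under the second one, it is tangent to the orbit. In both cases a Poisson central symbol is collective.

For $X=G/H$ we consider invariants of $H$ on the vector space $(\g/\h)^*$. A rational invariant is a quotient of two semi-invariant polynomials. If $H^\circ$ has no nontrivial character, these are $H^\circ$-invariant, hence integral over the $H$-invariants. In an orthogonal representation of a reductive group the generic orbits are closed \cite{Luna}, so that polynomial invariants separate them.
\end{proof}

\subsection{Problem setting}
We look for an algebra homomorphism from $\cZ(X)$ to the centre of $\cD_\lambda(X)^G$ that respects principal symbols. Our only hypothesis is the following one.
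\begin{itemize}
\item[(Q)] \emph{For every $k$, the map $\sigma:\cD^k_\lambda(X)^G\to\cS^k(X)^G$ is onto.}
\end{itemize}

\begin{prop}\label{Q}
Condition {\rm(Q)} holds in each of the following cases:
\begin{itemize}
\item $G$ preserves a linear connection on $X$, for instance $X=G/H$ and $\h$ has an $H$-stable complement in $\g$;
\item $G$ is reductive and $X$ is affine;
\item $X=G/H$, where $G$ and $H$ are defined over $\R$ and $H(\R)$ is Zariski dense in $H$, $m\geq2$, $\lambda\in\R$, and $G(\R)$ preserves a projective class of torsion-free connections on $G(\R)/H(\R)$.
\end{itemize}
\end{prop}
\begin{proof}
In the first case, one contracts the symbol with an iterated covariant derivative. In the second one, $\sigma:\cD_\lambda^k(X)\to\cS^k(X)$ is a surjection of completely reducible modules. For the third one, the main theorem of \cite{MR} provides a quantization that is natural in the connection and depends only on its projective class, unless the difference of the weights is one of the numbers $(m+2k-l)/(m+1)$, $1\leq l\leq k$. Here the difference is $0$. This quantization is $G(\R)$-equivariant, and we conclude by (\ref{hom}).
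\end{proof}

\section{Reduction at the generic covector}
Let $E=\C(T^*X)$ and let $\Omega$ be an algebraic closure of $E$. The \emph{generic covector} is the point $z\in T^*X(\Omega)$ such that $h(z)=h$ for all $h\in E$. Its base point $x$ lies in every chart, and we denote its components by $\zeta_i$. We set $\xi=\mu(z)$. Until the statement of theorem \ref{main}, groups, Lie algebras and varieties are considered over $\Omega$, while $\cD_\hbar(X)$ and $\cZ(X)$ keep their complex coefficients.

A tangent vector at $z$ is the same thing as a $\C$-linear derivation $\partial$ of $\Omega$. One has $d_zh(\partial)=\partial h$ for $h\in E$, and $d_z\mu(\partial)=\partial\xi$, where $\partial$ acts on the coordinates of $\xi$ in a complex basis.

\subsection{A canonical pair of subalgebras}
We put $\beta(Y,Y')=\xi([Y,Y'])$ and we write $\fn^\beta$ for the orthogonal in $\g$ of a subspace $\fn$. The next lemma is a variant of a classical induction of the orbit method \cite{Du82}.

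\begin{lem}\label{pair}
The form $\beta$, taken up to a scalar, canonically determines two subalgebras $\fn\subset\fr$ of $\g$ with the following properties.
\begin{enumerate}
\item $\fr=\fn^\beta$ is the Lie algebra of a connected algebraic subgroup $R$, and $\fn$ is an ideal of $\fr$ contained in the Lie algebra $\fu$ of the unipotent radical $R_u$.
\item One has $[\fu,\fu]\subset\fn$, and $\beta$ is nondegenerate on $\fu/\fn$.
\item If $(\partial\xi)|_\fn=0$, then $\fr$, $\fn$ and $\nu=\xi|_\fn$ are defined over $\ker\partial$.
\end{enumerate}
\end{lem}
\begin{proof}
We start with $\fn_0=0$ and $\fr_0=\g$. If $(\fn_i,\fr_i,\fu_i)$ satisfies (1), we define
\[\fc_i=\{Y\in\fu_i:[Y,\fu_i]\subset\fn_i\},\qquad \fn_{i+1}=\fc_i\cap\fc_i^\beta,\qquad\fr_{i+1}=\fn_{i+1}^\beta .\]
The space $\fc_i$ is an ideal of $\fr_i$. Since $[\fc_i,\fu_i]\subset\fn_i$ and $\beta(\fr_i,\fn_i)=0$, the restriction of $\beta$ to $\fc_i\times\fu_i$ is $\fr_i$-invariant. Hence $\fu_i\cap\fc_i^\beta$ and $\fn_{i+1}$ are ideals of $\fr_i$ that contain $\fn_i$. It follows that $\fr_{i+1}$ is the stabilizer of $\xi|_{\fn_{i+1}}$ in $\fr_i$, so it is algebraic. It contains the isotropic space $\fn_{i+1}$ as an ideal of nilpotent elements. Thus (1) holds at the next step.

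We stop when $\fn_{i+1}=\fn_i$, and we drop the index. The ideal $(\fu\cap\fc^\beta)/\fn$ of the nilpotent algebra $\fu/\fn$ meets its centre $\fc/\fn$ trivially, so it is zero. Therefore $\beta$ embeds $\fu/\fn$ in $(\fc/\fn)^*$. This gives $\fc=\fu$ and (2).

For (3), suppose that $\fr_i$, $\fn_i$ and $\xi|_{\fn_i}$ are defined over $\ker\partial$. So are $\fu_i$, $\fc_i$ and $\fn_{i+1}$, because $[\fc_i,\fc_i]\subset\fn_i$. If $Y\in\fn_{i+1}$ and $\partial Y=0$, then $\partial(\xi(Y))=(\partial\xi)(Y)=0$. Hence $\xi|_{\fn_{i+1}}$ and its stabilizer $\fr_{i+1}$ are defined over $\ker\partial$.
\end{proof}

Let $\Sigma\subset T^*X$ be the subscheme defined by $\mu|_\fn=\nu$. Its tangent space at $z$ is
\[\fd=\{\partial:(\partial\xi)|_\fn=0\}.\]
Let $K_1\subset\Omega$ be the field of common constants of $\fd$. It is algebraically closed, and $\fr$, $\fn$, $\nu$ are defined over it.

\subsection{Casimir elements}
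The space $\fn_\nu=\{Y-\nu(Y):Y\in\fn\}$ generates a left ideal of $U_\hbar(\fr)$ that is two-sided. We denote the quotient by $\cU$. Then $\cU/\hbar\,\cU$ is the ring of functions on
\[A=\{\xi'\in\fr^*:\xi'|_\fn=\nu\}.\]
We recall the classical factorization of such an algebra.

The subspace $V=\{Y-\xi(Y):Y\in\fu\}$ of $\cU$ is isomorphic to $\fu/\fn$ and generates a Weyl algebra. The stabilizer $\fr\cap\fu^\beta$ of $\xi|_\fu$ is an extension of $\fr/\fu$ by $\fn$. We choose a Levi subgroup $L$ of the corresponding connected group, so that $R=L\ltimes R_u$ and $L$ preserves $V$. For $Y\in\fl$, let $Y_V$ be the symmetrized quadratic expression in $V$ that has the same commutators with $V$ as $Y$. The map $Y\mapsto Y-Y_V$ identifies $\cU$ with the tensor product of $U_\hbar(\fl)$ and the Weyl algebra.

Every element of $\fl\cong\fl^*$ lies in a Borel subalgebra, so we can choose a Borel subgroup $B_L$ of $L$ with $\xi([\fb_L,\fb_L])=0$. We also choose a maximal torus $T\subset B_L$, with Weyl group $W$, and a $B_L$-stable Lagrangian subspace $\fv/\fn$ of $\fu/\fn$. The group $B=B_L\ltimes\exp\fv$ is connected and solvable, and $\xi([\fb,\fb])=0$. We set
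\[\eta=\xi|_\ft,\qquad\rho_B=\tfrac12\operatorname{tr}_{\fb/\fn}|_\ft,\]
and we view the elements of $\ft^*$ as characters of $\fb$. The character lattice gives $\ft^*$ a rational structure. The trace form of our representation of $G$ gives it a $W$-invariant scalar product, rational and positive definite on the lattice.

Let $c=(c_1,\dots,c_\ell)$ be basic homogeneous $W$-invariant polynomials on $\ft^*$, with rational coefficients. The Harish-Chandra isomorphism turns them into central elements of $U_\hbar(\fl)$, hence into central elements $\hat c_i$ of $\cU$. We still write $c_i$ for the function on $A$ obtained from $\hat c_i$ at $\hbar=0$.

\begin{lem}\label{cas}
\begin{enumerate}
\item The elements $\hat c_i$ do not depend on the choice of $L$, and they are defined over $K_1$.
\item Each fibre of $c:A\to\Omega^\ell$ is a finite union of $R$-orbits.
\item Let $v$ be a vector of a $U_\hbar(\fr)$-module such that $Yv=(\xi+\vartheta)(Y)v$ for $Y\in\fb$, where $\vartheta\in\ft^*$ may depend on $\hbar$ and on other parameters. Then $\hat c_iv=c_i(\eta+\vartheta+\hbar\rho_B)v$. In particular $c(\xi')=c(\eta+\vartheta)$ if $\xi'\in A$ restricts to $\xi+\vartheta$ on $\fb$.
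\end{enumerate}
\end{lem}
\begin{proof}
Two choices of $L$ are conjugate under $\exp\fn$, which acts trivially on $\cU$. The construction of $\hat c_i$ thus uses only the extension $\xi|_\fu$ of $\nu$. The group $R_u$ permutes these extensions transitively and fixes $\hat c_i$, so we may use an extension defined over $K_1$ instead. This proves (1).

At $\hbar=0$ the factorization gives $A\cong\fl^*\times V^*$. The $R$-orbits are the products of coadjoint orbits of $L$ with $V^*$, and (2) follows from the same statement for $\fl^*$.

In (3), $v$ is killed by the Lagrangian subspace of $V$ given by $\fv$. For $Y\in\fb_L$, every monomial of $Y_V$ has a factor in that subspace. Moving this factor to the right, we find $Y_Vv=-\frac\hbar2\operatorname{tr}_{\fv/\fn}(Y)v$. Hence $v$ is a highest weight vector for $U_\hbar(\fl)$, of weight $\eta+\vartheta+\frac\hbar2\operatorname{tr}_{\fv/\fn}$, and Harish-Chandra's formula applies. The last assertion is the case $\hbar=0$.
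\end{proof}

\subsection{Test vectors}
Let $Z=B\cdot x$, and let $B_x$ be the stabilizer of $x$. The group $B/([B,B]B_x)$ is the product of a torus and a vector group. We choose a basis $\chi_1,\dots,\chi_d$ of its characters, and we call $\fa\subset\ft^*$ their span. Since $\xi|_\fb$ vanishes on $[\fb,\fb]+\fb_x$, it comes from an invariant one-form on this group. Pulling back to $Z$, we obtain a regular function $e_0$, invertible functions $e_1,\dots,e_d$ and scalars $\kappa_i\in\Omega$ such that the form
\begin{equation}\label{alpha}
\alpha=de_0+\sum_{i=1}^d\kappa_i\frac{de_i}{e_i}
\end{equation}
satisfies $\alpha(Y_X)=\xi(Y)$, and such that $Y_Xe_i=\chi_i(Y)e_i$, for $Y\in\fb$ and $i\geq1$. In particular
\[\eta=\sum_i\kappa_i\chi_i,\qquad z|_{T_xZ}=\alpha(x).\]

We fix a chart $X^\circ$. On a smaller affine neighbourhood $X'$ of $x$, defined over $\Omega$, we take \'etale coordinates $y=(y',y'')$ such that $Z'=Z\cap X'$ is given by $y''=0$. For a closed one-form $\omega$ on $Z'$, consider the $\cD_\hbar(X')$-module with one generator $\delta$ and the relations
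\begin{equation}\label{test}
y''\delta=0,\qquad\hbar\partial_{y'_a}\delta=(\alpha+\hbar\omega)(\partial_{y'_a})\,\delta .
\end{equation}
The vectors $(\hbar\partial_{y''})^I\delta$ form a basis of this module over $\cO(Z')[\hbar]$. One may think of $\delta$ as a Dirac distribution along $Z$, multiplied by $\exp\int(\alpha/\hbar+\omega)$.

\begin{lem}\label{tv}
There are invertible functions $e',e''$ on $Z'$, complex numbers $b_i$, and an element $\rho\in\ft^*$, defined over $\C$ and orthogonal to $\fa$, with the following property. Let $s=(s_1,\dots,s_d)$ be parameters, and let $\cN_s$ be the module {\rm(\ref{test})} associated with
\[\omega=\lambda\frac{de'}{e'}-\frac{de''}{e''}+\sum_{i=1}^d(b_i+s_i)\frac{de_i}{e_i}.\]
Then its generator $\delta_s$ satisfies
\begin{equation}\label{eig}
\fn_\nu\delta_s=0,\qquad\hat c\,\delta_s=c\Big(\eta+\hbar\rho+\hbar\sum_is_i\chi_i\Big)\delta_s.
\end{equation}
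\end{lem}
\begin{proof}
For $Y\in\fb$, the field $Y_X$ is tangent to $Z$. If $Y''_a$ are its components along $y''$, the relations (\ref{test}) give
\[Y\delta=\Big(\xi(Y)+\hbar\omega(Y_X)+\hbar\lambda\operatorname{div}Y_X-\hbar\sum_a\partial_{y''_a}Y''_a\Big)\delta .\]
On $Z'$, the functions $\operatorname{div}Y_X$ and $\sum_a\partial_{y_a''}Y''_a$ are the logarithmic Lie derivatives of $dx$ and $dy''$. These are frames of two $B$-equivariant line bundles on $Z$. As $B$ is connected and solvable, every character of $B_x$ extends to $B$. The two bundles therefore have nowhere vanishing semi-invariant sections $e'dx$ and $e''dy''$, say of weights $\chi'$ and $\chi''$. We obtain
\[Y\delta_s=\Big(\xi+\hbar\big(\lambda\chi'-\chi''+\textstyle\sum_i(b_i+s_i)\chi_i\big)\Big)(Y)\,\delta_s .\]
We choose the $b_i$ so that $\rho=\lambda\chi'-\chi''+\rho_B+\sum_ib_i\chi_i$ is orthogonal to $\fa$, and we apply lemma \ref{cas}.
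\end{proof}

\section{Construction of the central operators}
\subsection{The formal solution}
For $P\in\cD_\hbar(X^\circ)\otimes\Omega$, let $P(z)$ be the value at $z$ of $P$ modulo $\hbar$, and let $\fm$ be the kernel of $P\mapsto P(z)$. Note that $\hbar\in\fm^2$. The $\fm$-adic completion $\cK$ is the algebra of formal series in $\hbar$, $x^i-x^i(z)$ and $\hbar\partial_i-\zeta_i$. It does not depend on the chart. It is local and Noetherian, and its left ideals are closed. We set
\[\cM=\cK/\cK\fn_\nu .\]
Then $\cM/\hbar\cM$ is the completed local ring of $\Sigma$ at $z$.

The algebras $\cU$ and $\cD_\hbar(X)^G$ act on $\cM$ by right multiplication, and these actions commute. The relations (\ref{test}) with $s=0$ define a quotient $\cK\delta_0$ of $\cM$. It is the space of formal series in $\hbar$, $y'-y'(x)$ and $\hbar\partial_{y''}-z(\partial_{y''})$, so it is nonzero and has no $\hbar$-torsion.

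A derivation $\partial\in\fd$ acts on $\cD_\hbar(X^\circ)\otimes\Omega$ through the second factor. It maps $\fm^k$ into $\fm^{k-1}$ and preserves $\fn_\nu$, so it acts on $\cM$.

\begin{defi}
An element is \emph{horizontal} if it is killed by every $\partial\in\fd$.
\end{defi}

The images in $\cM$ of $\cD_\hbar(X)$ and of the $\hat c_i$ are horizontal.

\begin{lem}\label{hor}
\begin{enumerate}
\item A horizontal element of $\cM/\hbar\cM$ that vanishes at $z$ is zero.
\item The module $\cM$ has no $\hbar$-torsion, and $\cD_\hbar(X)\to\cM$ is injective.
\item A horizontal element of $\cM$ whose image in $\cK\delta_0$ is zero is itself zero.
\end{enumerate}
\end{lem}
\begin{proof}
We claim that a proper $\fd$-stable ideal of $\cM/\hbar\cM$ is zero. If $h\in\cS(X^\circ)$, then $\partial(h-h(z))=-d_zh(\partial)$. On the graded ring of $\cM/\hbar\cM$, the element $\partial$ thus induces an $\Omega$-linear derivation of degree $-1$, given in degree one by minus the pairing with $\partial\in T_z\Sigma$. Since $\fd=T_z\Sigma$, Euler's identity shows that these derivations cannot all kill a nonzero homogeneous element of positive degree. We get the claim by applying this to an element of least order in the ideal. Assertion (1) follows.

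The kernel of $\hbar^k:\cM/\hbar\cM\to\hbar^k\cM/\hbar^{k+1}\cM$ is a $\fd$-stable ideal. It is proper, because $\hbar^k\delta_0\notin\hbar^{k+1}\cK\delta_0$. Hence it is zero. As $\bigcap_k\hbar^k\cM=0$, there is no $\hbar$-torsion. On a chart, a nonzero element of $\cD_\hbar(X)$ has the form $\hbar^kP$ with $P(z)\neq0$, which gives (2).

In (3), if the element is not zero, we may divide it by a power of $\hbar$ and assume that it is not in $\hbar\cM$. By (1) its value at $z$ is not zero. It is then represented by a unit of $\cK$, which cannot kill $\delta_0$.
\end{proof}

Let $K_2\subset\Omega$ be the algebraic closure of $K_1(c(\eta))$. Since $c$ is a finite map, it is also the algebraic closure of $K_1(\kappa_1,\dots,\kappa_d)$.

\begin{lem}\label{kappa}
The $\kappa_i$ are algebraically independent over $K_1$, and $\cZ(X)\subset K_2$.
\end{lem}
\begin{proof}
Choose covectors $z_i\in T^*_xX$ that extend the $de_i/e_i$. The points $z+\sum_i\theta_iz_i$ lie in $\Sigma$, and by lemma \ref{cas} the function $c\circ\mu$ takes there the value $c(\eta+\sum_i\theta_i\chi_i)$. A polynomial relation over $K_1$ between the $c_i(\eta)$ gives a horizontal function on $\Sigma$ that vanishes at $z$. By lemma \ref{hor}, the relation holds on the whole of $c(\fa)$, which has dimension $d$. Hence $K_2$ has transcendence degree at least $d$ over $K_1$. This proves the first assertion.

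Let $\partial$ be a derivation of $\Omega$ that kills $K_2$. The fibre of $c:A\to\Omega^\ell$ through $\xi|_\fr$ is defined over $K_2$, and so is each of its finitely many $R$-orbits. Hence $(\partial\xi)|_\fr$ is tangent to the orbit of $\xi|_\fr$. The annihilator of $\fr=\fn^\beta$ in $\g^*$ is $\fn\cdot\xi$, so that $\partial\xi\in\fr\cdot\xi$. In other words, $\partial\in\fr\cdot z+\ker d_z\mu$. Thus every $f\in\cZ(X)$ is killed by all such $\partial$, which means that $f\in K_2$.
\end{proof}

In particular $\eta$ is a generic point of $\fa$. It follows that $\fa$ is the smallest rational subspace that contains $\eta$, that the stabilizer of $\eta$ in $W$ fixes $\fa$ pointwise, and that $c|_\fa$ is an immersion at $\eta$.

The ring $\cC=\Omega[[c-c(\eta),\hbar]]$ acts on $\cM$ on the right, through $c_i\mapsto\hat c_i$. We introduce formal variables $\theta_1,\dots,\theta_d$, we write $\theta=\sum_i\theta_i\chi_i$, and we define
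\[\pi:\cC\to\Omega[[\theta,\hbar]]:c\mapsto c(\eta+\theta+\hbar\rho).\]
This map is onto, by the immersion property. We let $\fd$ act on the two rings so that $\hbar$, the $c_i$ and the $\kappa_i+\theta_i$ are horizontal. Then $\pi$ commutes with $\fd$.

\begin{prop}\label{can}
The action of $\cC$ on $\cM$ factors through $\pi$. The resulting action of $\Omega[[\theta,\hbar]]$, seen as a ring of formal functions on $\fa$ at $\eta$, does not depend on the choice of $B$, of $T$ or of the coordinates.
\end{prop}
\begin{proof}
We number the $c_i$ so that $c_1,\dots,c_d$ are coordinates on $\fa$ at $\eta$. Then $\pi$ is an isomorphism on the series in these variables and $\hbar$. Its inverse $\iota$ commutes with $\fd$. The kernel of $\pi$ is generated by the horizontal elements $c_i-\iota\pi(c_i)$. By (\ref{eig}), a series $\varphi\in\cC$ acts on $\delta_0$ by $\pi(\varphi)|_{\theta=0}$. These generators therefore kill $\delta_0$. By lemma \ref{hor} they kill $1\in\cM$, and hence $\cM$.

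Other choices lead to $T'$, $\eta'$, $\fa'$, $\rho'$ and $\delta_0'$. Since $c(\eta')=c(\xi|_\fr)=c(\eta)$, we can identify $T'$ with $T$ by a conjugation in $R$ so that $\eta'=\eta$. Then $\fa'=\fa$. The module $\cK\delta'_0$ is a torsion-free quotient of $\cM$, so the homomorphism $c\mapsto c(\eta+\hbar\rho')$ factors through $\pi$. Thus there are $\theta(\hbar)\in\hbar\fa[[\hbar]]$ and $w\in W$ such that
\[\eta+\hbar\rho'=w\big(\eta+\theta(\hbar)+\hbar\rho\big).\]
At $\hbar=0$ we see that $w$ fixes $\eta$, hence $\fa$ pointwise. Since $\rho$ and $\rho'$ are orthogonal to $\fa$, we get $\theta(\hbar)=0$ and $\rho'=w\rho$. The two maps $\pi$ are therefore equal.
\end{proof}

By lemma \ref{kappa} and Hensel's lemma, there is a unique $K_1$-algebra homomorphism $K_2\to\Omega[[\theta]]$ that sends $\kappa_i$ to $\kappa_i+\theta_i$ and is the inclusion at $\theta=0$. It is the Taylor expansion $h\mapsto h(\kappa+\theta)$. Its image is horizontal, because its composition with $\partial\in\fd$ is a derivation that vanishes on $K_1(\kappa)$.

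\begin{defi}
The \emph{formal quantization} of $h\in K_2$ is $\tilde h=1\cdot h(\kappa+\theta)\in\cM$.
\end{defi}

It is horizontal, and $\tilde h(z)=h$. We need its behaviour under three kinds of automorphisms $\gamma$ of the sheaf $\cD_\hbar$:
\begin{itemize}
\item the elements of $G(\C)$;
\item the \emph{homotheties}, which multiply the part of degree $k$ by $a^k$, where $a\in\C^*$;
\item the \emph{twists} $\hbar v\mapsto\hbar v+\chi_X(v)$, where $\chi_X$ is a closed $G$-invariant one-form, defined over $\C$, such that $\chi(Y)=\chi_X(Y_X)$ is constant for each $Y\in\g$.
\end{itemize}
Each of them acts on $E$. If $\tau$ is any extension of this action to $\Omega$, then $\gamma\otimes\tau$ preserves $\fm$ and acts on $\cK$. The value at $z$ of $(\gamma\otimes\tau)P$ is $\tau(P(z))$.

\begin{lem}\label{sym}
The map $\gamma\otimes\tau$ acts on $\cM$, and $(\gamma\otimes\tau)\tilde h=\widetilde{\tau h}$ for $h\in K_2$.
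\end{lem}
\begin{proof}
On $\g\subset U_\hbar(\g)$, the map $\gamma\otimes\tau$ is given by a semilinear automorphism that comes from the group and preserves the trace form. This is followed by the multiplication by $a$ for a homothety, and by $Y\mapsto Y+\chi(Y)$ for a twist. In all cases it preserves the space of the elements $Y-\xi(Y)$, and the form $\beta$ up to a scalar. It therefore preserves $\fr$, $\fn_\nu$, $V$, $K_1$ and $K_2$, and it carries $(L,B,T)$ to another admissible choice.

Let us identify the two tori by this map. In the first case, $\hat c$, $\eta$ and $\delta_0$ go to the corresponding objects of the new choice. A homothety in addition multiplies the argument of $c$, $\eta$, $\theta$ and $\hbar$ by $a$. A twist translates the argument of $c$ and $\eta$ by $\chi|_\ft$, and it fixes $\theta$. None of these operations changes $\rho$ or the formula $c\mapsto c(\eta+\theta+\hbar\rho)$. We conclude by proposition \ref{can} and the uniqueness of the Taylor expansion.
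\end{proof}

\subsection{Absence of poles}
We shall pass to positive characteristic by means of the following remark.

\begin{lem}\label{spec}
Let $\Lambda_0\subset\Lambda$ be finitely generated domains of characteristic zero, and let $t\in\Lambda$ be nonzero, with $t\Lambda\cap\Lambda_0=0$. For infinitely many primes $p$, there is a homomorphism from $\Lambda$ to a discrete valuation ring of characteristic $p$ that maps $\Lambda_0$ into $\F_p$ and $t$ to a nonzero element of the maximal ideal.
\end{lem}
\begin{proof}
By generic freeness, we may invert an element of $\Lambda_0$ and assume that $\Lambda/t\Lambda$ is a nonzero free $\Lambda_0$-module. The ring $\Lambda_0$ maps to a number field, in which infinitely many primes split completely. So it maps to $\F_p$ for infinitely many $p$. In $\Lambda\otimes_{\Lambda_0}\F_p$, the element $t$ is neither a zero divisor nor a unit. The spectrum of this ring thus contains an irreducible curve that meets $\{t=0\}$ without being contained in it. We take the local ring of its normalization at a zero of $t$.
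\end{proof}

The next proposition is the main step of the proof.

\begin{prop}\label{poles}
Let $f\in\cZ(X)$, $P\in\cD_\hbar(X)^G$ and $j\geq1$. Assume that $\tilde f-P=\hbar^j\Phi$ in $\cM$ and that $g=\Phi(z)$ belongs to $E$. Then $g$ is regular on $T^*X$.
\end{prop}
\begin{proof}
\emph{Step 1: a finite identity.} We fix a chart $X^\circ$. Since $\hbar^j\fm\subset\fm^{2j+1}$, we have $P\equiv\tilde f-\hbar^jg$ modulo $\fm^{2j+1}\cM$. We truncate the series $\iota(f(\kappa+\theta))-\hbar^jg\in\cC$ after degree $2j$, we substitute $\hat c$ for $c$, and we lift the result to an element $C\in U_\hbar(\fr)$. Then, in $\cD_\hbar(X^\circ)\otimes\Omega$,
\begin{equation}\label{id}
P-C=\sum_aP_aN_a+M,\qquad N_a\in\fn_\nu,\quad M\in\fm^{2j+1}.
\end{equation}
The operator $P$ commutes with $C$ and with the $N_a$. By (\ref{eig}), there is a polynomial $\psi\in\Omega[s,\hbar]$ such that
\begin{equation}\label{psi}
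N_a\delta_s=0,\qquad C\delta_s=\psi(s)\delta_s,\qquad\psi(0)\equiv f-\hbar^jg\pmod{\hbar^{j+1}}.
\end{equation}
Let $n$ be a bound for its degree in $s$.

\emph{Step 2: reduction modulo $p$.} Suppose that $g$ has a pole along a prime divisor of $T^*X^\circ$. All our data are defined over a finite extension of $E$. In this extension we choose a discrete valuation ring that dominates the local ring of the divisor, and a uniformizer $t$. The point $z$ and the value $f$ are integral for this ring.

We can then choose a finitely generated subring $\Lambda$ of the valuation ring, and an integer $n_0\geq0$, with the following properties.
\begin{itemize}
\item It contains $t$, $f$, $(tg)^{-1}$, the $t^{n_0}\kappa_i$, and the ring $\Lambda_0=\mathbb{Z}[\lambda,b_1,\dots,b_d]\subset\C$.
\item The chart $X^\circ$, the operator $P$ and the point $z$ are defined over $\Lambda$.
\item The open set $X'\ni x$, its coordinates, the functions $e_i,e',e''$ and all the identities of step 1 are defined over $\Lambda[1/t]$.
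\end{itemize}
Here the algebra of operators over any ring is the one generated by functions and vector fields, without divided powers. It commutes with base change.

Nonzero complex numbers are units of the valuation ring, so lemma \ref{spec} applies. We use it with a prime $p>dn(n_0+2)$, and we keep the same letters for the specialized data. They are now defined over an algebraically closed field $F$ of characteristic $p$, with a valuation ring $O$. The chart, $P$, $z$ and $f$ are defined over $O$. The element $t\neq0$ lies in the maximal ideal, and $g^{-1}\in tO$. Let $\varepsilon=t^{n_0/p}$. We shall prove that
\begin{equation}\label{goal}
\varepsilon^{dn}g\in O.
\end{equation}
This is a contradiction, because $dnn_0<p$.

\emph{Step 3: finite-dimensional modules.} Let $F'$ be an algebraic closure of $F(\hbar)$. We consider the solutions $s\in F'^d$ of
\begin{equation}\label{AS}
s_i^p-s_i=\kappa_i/\hbar,\qquad i=1,\dots,d,
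\end{equation}
and the corresponding modules $\cN_s$ over $F'$.

We recall three facts (see \cite[\S1.3]{BMR} and \cite[\S5]{Katz}). The $p$-th powers of functions and of coordinate vector fields are central in the algebra of operators. If $\partial_i=\sum_aJ_a\partial_{y_a}$ is a change of \'etale coordinates, then $\partial_i^p=\sum_aJ_a^p\partial_{y_a}^p$. Finally, for a coordinate field $\partial$ and a function $h$, the operator $(\partial+h)^p$ acts on functions as the multiplication by $h^p+\partial^{p-1}h$.

The last expression is additive in $h$. It equals $h^p$ if $h=\partial e$, and it equals $(b^p-b)(\partial e/e)^p$ if $h=b\,\partial e/e$ with $b$ constant. Now $\lambda$ and the $b_i$ lie in $\F_p$, and (\ref{AS}) says that $b=\kappa_i/\hbar+s_i$ satisfies $b^p-b=(\kappa_i/\hbar)^p$. In view of (\ref{alpha}) and (\ref{test}), we obtain
\[(\hbar\partial_{y'_a})^p\delta_s=\alpha(\partial_{y'_a})^p\,\delta_s .\]

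Let $\cV_s$ be the quotient of $\cN_s$ by the central elements $h^p-h(x)^p$, for $h\in\cO(X')$, and $(\hbar\partial_{y''_a})^p-z(\partial_{y''_a})^p$. It has dimension $p^m$ and is generated by $\delta_s$. Since $z|_{T_xZ}=\alpha(x)$, every $(\hbar\partial_{y_a})^p$ acts on it by $z(\partial_{y_a})^p$. Consequently
\begin{equation}\label{pchar}
h^p=h(x)^p\quad\mbox{and}\quad(\hbar\partial_i)^p=\zeta_i^p\quad\mbox{on }\cV_s.
\end{equation}

\emph{Step 4: two estimates for an eigenvalue.} We choose an eigenvector $v$ of $P$ in the span of the vectors $P^k\delta_s\in\cV_s$, and we call $\phi(s)\in F'$ its eigenvalue.

By (\ref{pchar}), and because $z$ is defined over $O$, the operators of $\cD_\hbar(X^\circ)$ defined over $O$ act on $\cV_s$ through a finite $O[\hbar]$-algebra. Hence
\begin{equation}\label{est1}
\phi(s)\mbox{ is integral over }O[\hbar].
\end{equation}

Next, let $\operatorname{ord}$ be \emph{any} valuation of $F'$ that is trivial on $F$ and satisfies $\operatorname{ord}\hbar=1$. By (\ref{pchar}), the endomorphisms
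\[\hbar^{-1/2}(x^i-x^i(z)),\qquad\hbar^{-1/2}(\hbar\partial_i-\zeta_i)\]
of $\cV_s$ have vanishing $p$-th powers, and their commutators are $0$ or $\pm1$. They generate a finite algebra $\mathcal{A}$ over the valuation ring of $\operatorname{ord}$. Every function acts on $\cV_s$ as a polynomial in the $x^i-x^i(z)$, so $\fm$ acts through $\hbar^{1/2}\mathcal{A}$. The eigenvalues of $M$ therefore have order at least $j+\frac12$. Since $P$ commutes with $C$ and the $N_a$, we have $N_av=0$ and $Cv=\psi(s)v$. Then (\ref{id}) gives $Mv=(\phi(s)-\psi(s))v$, whence
\begin{equation}\label{est2}
\operatorname{ord}\big(\phi(s)-\psi(s)\big)\geq j+\tfrac12 .
\end{equation}

\emph{Step 5: interpolation.} We fix one solution $s$ of (\ref{AS}). Then $s+I$ is a solution for every $I\in\{0,\dots,n\}^d$. Lagrange's formula gives
\[\psi(0)=\sum_IL_I(s)\,\psi(s+I),\]
where the $L_I$ are polynomials over $\F_p$ of degree at most $dn$. We set
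\[\Theta=(\varepsilon\hbar)^{dn}\Big(f-\sum_IL_I(s)\,\phi(s+I)\Big)\in F'.\]
Equation (\ref{AS}) can be written
\[(\varepsilon\hbar s_i)^p-(\varepsilon\hbar)^{p-1}(\varepsilon\hbar s_i)=t^{n_0}\kappa_i\hbar^{p-1}.\]
Thus $\varepsilon\hbar s_i$ is integral over $O[\hbar]$, and so is $\Theta$ by (\ref{est1}).

Equation (\ref{AS}) also gives $\operatorname{ord}s_i\geq-1/p$. Since $dn/p<\frac12$, we deduce from (\ref{psi}) and (\ref{est2}) that
\[\operatorname{ord}\big(\Theta-\varepsilon^{dn}g\,\hbar^{dn+j}\big)>dn+j .\]
This holds for every choice of $\operatorname{ord}$, so it holds for all the conjugates of $\Theta$ over $F(\hbar)$. If $r$ is the degree of $\Theta$, the lowest term in $\hbar$ of its norm is therefore $(\varepsilon^{dn}g)^r\hbar^{r(dn+j)}$. This norm lies in $O[\hbar]$, which is integrally closed. Hence $(\varepsilon^{dn}g)^r\in O$, and (\ref{goal}) follows.

So $g$ has no pole on the smooth variety $T^*X^\circ$, and the chart was arbitrary.
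\end{proof}

\subsection{The main result}
We now return to complex coefficients.

\begin{thm}\label{main}
Let a linear algebraic group $G$ act on a smooth irreducible variety $X$, let $\lambda\in\C$, and assume {\rm(Q)}. Then there is an injective algebra homomorphism $q$ from $\cZ(X)$ to the centre of $\cD_\lambda(X)^G$ such that
\[q(f)\in\cD_\lambda^k(X)\quad\mbox{and}\quad\sigma(q(f))=f,\qquad\forall f\in\cZ(X)\cap\cS^k(X).\]
If $\cZ(X)$ is the Poisson centre of $\cS(X)^G$, in particular if the invariant symbols separate the generic orbits, then $q$ is an isomorphism from this Poisson centre onto the centre of $\cD_\lambda(X)^G$.
\end{thm}
\begin{proof}
Let $f\in\cZ(X)$ be homogeneous of degree $k$. We construct, for every $j\geq1$, an element $P_j\in\cD_\hbar(X)^G$ of degree $k$ such that $\tilde f-P_j\in\hbar^j\cM$. By (Q) there is an invariant $P_1$ of degree $k$ with $P_1(z)=f$, and it is suitable by lemma \ref{hor}.

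Suppose that $P_j$ is known, and write $\tilde f-P_j=\hbar^j\Phi$. By lemma \ref{hor}, $\Phi$ is unique and horizontal. Let $g=\Phi(z)$. Lemma \ref{sym} with $\gamma=1$ shows that $g$ is fixed by the Galois group of $\Omega/E$, so that $g\in E$. The same lemma, applied to $G$ and to the homotheties, shows that $g$ is invariant and homogeneous of degree $k-j$. By proposition \ref{poles}, it is a symbol.

If $j\leq k$, condition (Q) provides $P'\in\cD_\hbar(X)^G$ of degree $k-j$ with $P'(z)=g$. If $j>k$, then $g=0$ and we take $P'=0$. The element $\Phi-P'$ is horizontal and vanishes at $z$, so it lies in $\hbar\cM$. We set $P_{j+1}=P_j+\hbar^jP'$.

The sequence $P_j$ is stationary, and its limit $P_f$ has image $\tilde f$ in $\cM$. By lemma \ref{hor}, this property characterizes $P_f$, and $f\mapsto P_f$ extends linearly to $\cZ(X)$.

Let $P\in\cD_\hbar(X)^G$. Its right action on $\cM$ commutes with that of $\cC$, so that, in $\cM$,
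\[P_fP=\big(1\cdot f(\kappa+\theta)\big)\cdot P=P\cdot f(\kappa+\theta)=PP_f .\]
Hence $P_f$ is central. For $P=P_{f'}$, the same equalities give $P_fP_{f'}=1\cdot(ff')(\kappa+\theta)=P_{ff'}$. We define $q(f)$ as the value of $P_f$ at $\hbar=1$. It has the required principal symbol, so $q$ is injective.

Finally, by (Q), the principal symbol of a central invariant operator is Poisson central in $\cS(X)^G$. If all such symbols are collective, we can lower the order of a central operator by subtracting an element of the image of $q$. Surjectivity follows by induction.
\end{proof}

\noindent{\bf Remarks:}
\begin{itemize}
\item By propositions \ref{sep} and \ref{Q}, Duflo's conjecture holds for an algebraic homogeneous space $G/H$ when $H$ is reductive and preserves a nondegenerate quadratic form on $\g/\h$. It also holds when $H^\circ$ has no nontrivial character and $G$ preserves a connection or, on a real form, a projective structure. This includes all the spaces with $H$ semisimple.
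\item In the projective case, the formula of \cite{MR} transports the composition of operators to a product $\star$ on symbols. Under the separation hypothesis, the theorem says that the centre of $(\cS(X)^G,\star)$ is a trivial deformation of the Poisson centre.
\item The case $X=G$ gives back the existence of Duflo's isomorphism for algebraic groups. For $G$ reductive and $\lambda=0$, the existence of $q$ is part of Knop's theorem. Neither result is used in the proof, which relies only on the Harish-Chandra isomorphism of a reductive Lie algebra.
\item We make no claim when (Q) fails, nor about Poisson central symbols that are not collective.
\end{itemize}

By lemma \ref{sym}, if a twist fixes $f$, then it fixes $P_f$. This allows us to treat groups that are not algebraic.

\begin{thm}\label{riem}
Let $G$ be a connected Lie subgroup of $GL(n,\R)$, not necessarily closed, and let $H$ be a compact subgroup of $G$. Then the centre of the algebra of invariant differential operators on $G/H$ is isomorphic to the Poisson centre of the algebra of invariant symbols, by an isomorphism that respects principal symbols.
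\end{thm}
\begin{proof}
There is an invariant measure, so the weight plays no role and we take $\lambda=0$. Let $\g$ and $\h$ be the complexified Lie algebras, and let $\bar G$ and $\bar H$ be the Zariski closures in $GL(n,\C)$. The group $\bar G$ is connected, $\bar\g$ is the smallest algebraic Lie algebra that contains $\g$, and $[\bar\g,\bar\g]=[\g,\g]$ is algebraic \cite[\S7]{Borel}. The group $\bar H$ is reductive, has Lie algebra $\h$, and preserves a nondegenerate quadratic form on $\bar\g/\h$. Theorem \ref{main} thus gives an isomorphism $q$ between the two centres for $X=\bar G/\bar H$. By (\ref{hom}), the invariant symbols and operators of $G/H$ form subalgebras of those of $X$.

Let $f$ be Poisson central in $S(\g/\h)^H$. An element $Y\in\bar\g^H$ defines an invariant symbol of degree one, whose bracket with $f$ is $\pm\operatorname{ad}(Y)f$. The stabilizer $\mathfrak{s}$ of $f$ in $\bar\g^H$ is algebraic and contains $\g^H$. Since $H$ is compact and acts trivially on $\g/[\g,\g]$, we have $\g=\g^H+[\g,\g]$. The algebraic Lie algebra $\mathfrak{s}+[\g,\g]$ therefore contains $\g$, so it equals $\bar\g$. We can thus write $\bar\g=\g\oplus\mathfrak{e}$ with $\mathfrak{e}\subset\mathfrak{s}$. Then
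\[S(\bar\g/\h)^H=S(\g/\h)^H\otimes S(\mathfrak{e}),\]
and $f$ is Poisson central in this larger algebra. So $q(f)$ is defined.

Every $\chi\in(\bar\g/\g)^*$ defines a twist of $X$, which acts on the spaces (\ref{hom}) by $Y\mapsto Y\pm\chi(Y)$. These twists fix $f$, hence $q(f)$. By the Poincar\'e--Birkhoff--Witt theorem, their common fixed points in $U(\bar\g)/U(\bar\g)\h$ form $U(\g)/U(\g)\h$. Thus $q(f)$ is an invariant operator on $G/H$, and it is central.

Finally, $\h$ has an $H$-stable complement in $\g$, so every invariant symbol of $G/H$ is the principal symbol of an invariant operator. Surjectivity follows as in theorem \ref{main}.
\end{proof}

\end{document}
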